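\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Pb}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Tc}{\mathcal T}
\newcommand{\sH}{\mathsf H}
\newcommand{\sI}{\mathsf I}
\newcommand{\sD}{\mathsf D}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The optimal scale of quasi-symmetry for Laplace eigenfunctions}
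\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how large a ball has to be for every Laplace eigenfunction of frequency $\lambda$ to take each sign on a fixed proportion of its volume. On smooth surfaces, and on real-analytic manifolds of any dimension $d$, the radius $\lambda^{-1}\exp((\log\lambda)^{1-1/d})$ suffices, and the proportion depends only on $d$. On round spheres this scale is optimal, up to a constant in the exponent. This brings the quasi-symmetry theorems of Donnelly--Fefferman and Logunov--Nazarov from fixed balls down to the smallest possible ones, and solves a problem of Nazarov, Polterovich and Sodin. For random spherical harmonics we find the corresponding scale, and the order of the extreme deviations of the defect, answering a question of Muirhead and Wigman.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
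Let $(\M,g)$ be a closed connected Riemannian manifold of dimension $d\ge2$, and let $u\not\equiv0$ be a real-valued solution of
\[
\Delta u+\lambda^2u=0 .
\]
Both signs of $u$ occur in every ball whose radius is a large multiple of the Planck scale $1/\lambda$. We ask on which balls both signs occupy a substantial volume. The relevant quantity is the share of the minority sign,
\[
\Q_u(x;r):=\min_\pm\frac{|\{\pm u>0\}\cap B_r(x)|}{|B_r(x)|}=\frac{1-|\mathcal D_u(x;r)|}{2},
\]
where the \emph{defect} $\mathcal D_u(x;r)$ is the average of $\operatorname{sign}u$ over $B_r(x)$.

Donnelly and Fefferman \cite{DF} proved that, if $g$ is analytic and the ball is \emph{fixed}, then $\Q_u(x;r)\ge a(g)>0$ for large $\lambda$. This property is called quasi-symmetry. Logunov and Nazarov \cite{LN} have announced its extension to smooth surfaces. Nazarov, Polterovich and Sodin \cite{NPS} raised the problem of what survives on smaller balls. On surfaces, for discs whose inner half meets the nodal set, they proved that
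\begin{equation}\label{eq:NPS}
\Q_u(x;r)\ge\frac{a(g)}{\log\lambda\,\sqrt{\log\log\lambda}},
\end{equation}
and they found spherical harmonics and shrinking discs with $\Q_u\le C/\log\lambda$. So quasi-symmetry breaks down at some scale, which their results leave undetermined.

Muirhead and Wigman \cite{MW} recently studied the random version of this problem, for the stronger property of \emph{sign-balance}, namely that $\Q_u(x;r)\to\frac12$ uniformly in $x$. They showed that for random eigenfunctions it sets in at a power of $\log\lambda$ above the Planck scale. In this paper we solve the original, deterministic problem, and then apply the solution to the random one.

\subsection{Principal result I: Quasi-symmetry for all eigenfunctions}

\subsubsection{{\bf Quasi-symmetric sequences}}
We call $\M$ \emph{admissible} if either $d=2$ and $g$ is smooth, or $(\M,g)$ is real-analytic.

\begin{definition}
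A sequence of eigenfunctions $u_j$ is \emph{quasi-symmetric above the scale $r_j$} if
\[
\liminf_{j\to\infty}\ \inf_{x\in\M,\ r\ge r_j}\Q_{u_j}(x;r)>0 .
\]
\end{definition}

\subsubsection{{\bf Statement of principal result I}}
The first theorem is a lower bound valid at every scale.

\begin{theorem}\label{t:main}
Let $\M$ be admissible. There exist $\lambda_0=\lambda_0(\M)$, and $c>0$ depending only on $d$, such that for every eigenfunction $u$ with $\lambda\ge\lambda_0$,
\begin{equation}\label{eq:main}
\Q_u(x;r)\ge c\,\min\Big\{1,\ \frac{(\log(2+r\lambda))^d}{(\log\lambda)^{d-1}}\Big\}
\end{equation}
whenever $u$ has a zero in $B_{r/2}(x)$.
\end{theorem}

The last condition is automatic for $r\ge C(d)/\lambda$. The second theorem shows that \eqref{eq:main} is attained on the round sphere $\Sc^d$, where degree $\ell$ corresponds to $\lambda^2=\ell(\ell+d-1)$.

\begin{theorem}\label{t:sharp}
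There exists $C=C(d)$ such that for every $\ell\ge3$, $x\in\Sc^d$ and $r\ge2/\ell$, some spherical harmonic $f$ of degree $\ell$ satisfies
\[
\Q_f(x;r)\le C\,\frac{(\log(r\ell+\log\ell))^d}{(\log\ell)^{d-1}} .
\]
If $d=2$, the same holds with $r\ell$ in place of $r\ell+\log\ell$.
\end{theorem}

Thus \eqref{eq:main} gives the true order of the worst asymmetry on $\Sc^2$ for all $r\ge C/\ell$, and on $\Sc^d$ for all $r\ge(\log\ell)/\ell$. The two theorems immediately yield the critical scale.

\begin{corollary}\label{c:scale}
Let $\M$ be admissible and $a>0$. Every sequence of eigenfunctions with $\lambda_j\to\infty$ is quasi-symmetric above the scale
\begin{equation}\label{eq:scale}
r_j=\frac{\exp\big(a(\log\lambda_j)^{1-1/d}\big)}{\lambda_j}.
\end{equation}
On $\Sc^d$ this fails if $a$ is replaced by any sequence $a_j\to0$.
\end{corollary}

On a surface the scale is $e^{a\sqrt{\log\lambda}}/\lambda$. No assumption is made on the geodesic flow, and no eigenfunctions are discarded.

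\subsection{Principal result II: Quasi-symmetry for random spherical harmonics}
Let $H_\ell$ be the rotation-invariant Gaussian spherical harmonic of degree $\ell$ on $\Sc^d$, with unit variance. Its scale of quasi-symmetry is obtained from \eqref{eq:scale} by inserting one more logarithm.

\begin{theorem}\label{t:random}
There exist $c,C>0$, depending only on $d$, such that the following hold as $\ell\to\infty$.
\begin{enumerate}[i.]
\item With probability tending to $1$, for all $x\in\Sc^d$ and all $r\ge C/\ell$,
\[
\Q_{H_\ell}(x;r)\ge c\,\min\Big\{1,\ \frac{(\log r\ell)^d}{(\log\log\ell)^{d-1}}\Big\}.
\]
\item If $r_\ell\ge2/\ell$ and $\log(r_\ell\ell)=o((\log\log\ell)^{1-1/d})$, then $\inf_x\Q_{H_\ell}(x;r_\ell)\to0$ in probability.
\end{enumerate}
\end{theorem}

On a given ball, a small deviation of the defect has probability at least $\exp(-C(r\ell)^{2(d-1)})$, in the range of radii treated in \cite{MW}. Muirhead and Wigman ask \cite[\S2.2, Subject 3]{MW} whether such bounds fail for deviations close to $1$, and if so, what the correct order is. They do fail, and the exponent becomes super-polynomial in $r\ell$.

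\begin{theorem}\label{t:ld}
There exist $\eps_0,c,C>0$, depending only on $d$, with the following property. Let $\ell\ge C$, $x\in\Sc^d$, $0<\eps\le\eps_0$ and $r\ell\ge1/\eps$, and put $W:=\big(\eps^{-1}(\log r\ell)^d\big)^{1/(d-1)}$. If $W\le c\log\ell$, then
\[
\exp\big(-e^{CW}\big)\le\Pb\big(|\mathcal D_{H_\ell}(x;r)|\ge1-2\eps\big)\le\exp\big(-e^{cW}\big).
\]
If $W\ge C\log\ell$, the probability is zero.
\end{theorem}

\subsection{Outline of the rest of the paper}
In \S\ref{s:disc} we discuss earlier work and the ideas of the proofs. In \S\ref{s:stable} we prove quasi-symmetry on balls where $u$ grows in a stable way, and in \S\ref{s:spheres} we show that such balls are plentiful. Theorem \ref{t:main} is proved in \S\ref{s:lower}, Theorem \ref{t:sharp} in \S\ref{s:sharp}, and Theorems \ref{t:random} and \ref{t:ld} in \S\ref{s:random}.

\subsection*{Conventions}
The letters $c,C$ denote positive constants that may change from line to line. They depend only on $d$ unless stated otherwise, as do the constants implicit in $\asymp$. We write $S(x,r):=\sup_{B_r(x)}|u|$. A ball is \emph{small} if its radius is at most $r_0=r_0(\M)$. We take $r_0$ so small that, on balls of radius $Cr_0$ rescaled to unit size, the metric is as close to the Euclidean one as we need. In the analytic case this includes the holomorphic extension of its coefficients. This is why the constants do not depend on $\M$.

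\section{Discussion}\label{s:disc}

\subsection{{\bf Background and significance of the results}}

\subsubsection{Sign distribution of eigenfunctions}
Theorem \ref{t:main} contains the quasi-symmetry theorems of \cite{DF} and \cite{LN}. We know of \cite{LN} only through its description in \cite{MW}, and we do not use it. For $d=2$ the theorem also removes the factor $\sqrt{\log\log\lambda}$ from \eqref{eq:NPS}, as was predicted in \cite{NPS}. Han \cite{Han} adapted the method of \cite{DF} to nodal sets in shrinking balls, assuming that the $L^2$-mass is evenly spread over those balls. Here no such hypothesis is available, and $u$ may grow by a factor $e^{c\lambda}$ across a ball only $\lambda^{o(1)}$ wavelengths wide. One cannot replace quasi-symmetry by sign-balance in Corollary \ref{c:scale}, because of the toral examples in \cite{KWY}.

\subsubsection{Harmonic functions}
A harmonic function on a Euclidean ball, vanishing at the centre and with doubling index $N$, is positive on a proportion at least $c(\log N)^{1-d}$ of the ball. This is due to \cite{NPS} for $d=2$ and to Wang \cite{Wang} for $d\ge3$, and it is sharp. It is the Euclidean counterpart of the case $r\lambda\le C$ of \eqref{eq:main}. Covering a larger ball by Planck-scale balls only reproduces the same proportion. The main content of Theorem \ref{t:main} is the gain of the factor $(\log r\lambda)^d$.

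\subsubsection{Frequently oscillating functions}
The exponent $d/(d-1)$ also governs the minimal growth of frequently oscillating subharmonic functions. This was studied by Buhovsky, Gl\"ucksam, Logunov and Sodin \cite{BGLS} and by Gl\"ucksam \cite{Gl}, and their hierarchical examples suggested the network of tubes in \S\ref{s:sharp}. Their lower bounds concern functions that fall below one fixed level in most unit cubes. An asymmetric eigenfunction need have no such level, so our lower bound takes a different route.

\subsection{{\bf Further directions}}
\begin{enumerate}[(a)]
\item We do not determine the best constant in \eqref{eq:main} on large balls, nor the size of the deviation at which the regime of Theorem \ref{t:ld} begins.
\item We make no claim about smooth non-analytic metrics in dimension $d\ge3$. Admissibility is used only in Proposition \ref{p:stable}.
\item It is conjectured in \cite{MW} that most eigenfunctions of a chaotic manifold are sign-balanced above a polylogarithmic scale. We do not prove this. By Theorem \ref{t:local} below, quasi-symmetry at such scales would follow from a polylogarithmic bound on the local doubling indices.
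\end{enumerate}

\subsection{On the proofs}
Call a ball good if both signs occupy a fixed share of it. The proof of Theorem \ref{t:main} has three steps.

First, a ball on which $u$ grows at a large and stable rate is good, whatever its size relative to the wavelength. Stable growth was introduced for harmonic functions in \cite{Lo,LPS}, and for Euclidean harmonic functions this step is due to Wang \cite{Wang}. Our proof for analytic metrics follows his scheme. For smooth surfaces we instead combine a variant of an inequality of Dong \cite{Dong} with a second-order Taylor bound for subharmonic functions.

Second, unless $z$ is itself the centre of a good ball, most spheres $\partial B_\rho(z)$ contain the centre of a good ball of radius at least $\delta\rho$, where $\delta\asymp\log(r\lambda)/\log\lambda$. This step is in the spirit of Wiman--Valiron theory. It rests on a form of the frequency monotonicity of \cite{GL} that remains valid far above the Planck scale.

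Third, such a sphere crosses the layer at depth about $\delta\rho$ inside the union of all good balls. These layers are essentially disjoint for different dyadic $\rho$. Each of the $\asymp\log(r\lambda)$ scales therefore contributes a separate proportion $\delta^{d-1}$ of the volume, which gives \eqref{eq:main}.

For Theorem \ref{t:sharp} we approximate the constant $1$ by spherical harmonics outside a network of thin tubes. We use the duality between Runge approximation and propagation of smallness, as in \cite{RS}.

\section{Quasi-symmetry on balls of stable growth}\label{s:stable}

\subsection{Statement}
The function $u(x)e^{\lambda t}$ is harmonic on $\M\times\R$. Interior estimates, the gradient estimate for positive harmonic functions, and analytic regularity (see \cite[\S7]{DF}) give the following standard facts on small balls.
\begin{enumerate}
\item[(F1)] $\sup_{B_s(x)}(|u|+s|\nabla u|)^2\le Ce^{2\lambda s}s^{-d}\int_{B_{2s}(x)}u^2$.
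\item[(F2)] If $u$ has no zero in $B_s(x)$, then $\lambda+|\nabla u(x)|/|u(x)|\le C/s$.
\item[(F3)] There is $b=b(d)\ge100$ with the following property. If $g$ is analytic, then in normal coordinates at $y$ the function $u$ extends holomorphically to $\{\zeta\in\C^d:|\zeta|<100h\}$, where it is bounded by $Ce^{b\lambda h}S(y,bh)$.
\end{enumerate}
We fix this value of $b$ throughout.

\begin{proposition}\label{p:stable}
For every $A\ge1$ there exist $n_0,c_0>0$, depending only on $A$ and $d$, with the following property. Let $\M$ be admissible, let $B_{bh}(y)$ be small, and let $n\ge n_0$ satisfy
\[
\lambda h\le An,\qquad S(y,bh)\le e^{An}S(y,h).
\]
Assume that either (a) $\lambda h\ge n$, or (b) $S(y',h)\le e^{-n}S(y,h)$ for some $y'$ with $d(y,y')\le8h$. Then $\Q_u(y;bh)\ge c_0$.
\end{proposition}

In the rest of this section, constants may depend on $A$.

\subsection{Auxiliary lemmas}

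\begin{lemma}\label{l:bounded}
Let $B_{2s}(x)$ be small, and suppose that
\begin{equation}\label{eq:regular}
\lambda s\le K,\qquad u\text{ has a zero in }B_s(x),\qquad S(x,2s)\le K\,S(x,s).
\end{equation}
Then $\Q_u(x;2s)\ge c(K,d)>0$.
\end{lemma}

\begin{proof}
Rescale so that $s=1$ and $S(x,1)=1$. A sequence of counterexamples has a subsequence converging locally uniformly in the ball of radius $2$. The limit is a non-zero solution of a Helmholtz equation and has an interior zero. By Harnack's inequality it takes both signs, which is a contradiction.
\end{proof}

The next lemma concerns one complex variable. Part (ii.) plays the role of \cite[Proposition 5.11]{DF}. Part (iii.) is a version of a result in \cite[\S2]{Wang}, which is proved there by a compactness argument with the same auxiliary function.

\begin{lemma}\label{l:line}
Let $n\ge1$, and let $f$ be holomorphic in $|\zeta|<4$ and real on the real axis, with $|f|\le e^{An}$ and $\max_{[-1,1]}|f|\ge e^{-An}$.
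\begin{enumerate}[i.]
\item $\int_{-1}^1|\log|f(t)||\,dt\le Cn$.
\item For every $\eps>0$ there is $K=K(A,\eps)$ such that, for all $t\in[-1,1]$ outside a set of measure $\eps$,
\[
|f(t+\zeta)|\le|f(t)|\exp\big(Kn|\zeta|+Kn^2|\zeta|^2\big),\qquad|\zeta|\le1 .
\]
\item Suppose that $|f(0)|\ge1$, and that $|f|\le e^{-n}$ on an interval $J\subseteq[0,1]$ of length $1/40$. Then $|f'/f|\ge cn$ on a subset of $[-2,2]$ of measure at least $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Jensen's formula, $f$ has $m\le Cn$ zeros $a_j$ in $|\zeta|<3$. Dividing by their Blaschke product and applying Harnack's inequality, we get
\[
f(\zeta)=e^{\phi(\zeta)}\prod_{j\le m}(\zeta-a_j),\qquad|\Re\phi|+|\phi'|\le C_1n\quad\text{on }|\zeta|\le2 .
\]
This gives (i.). The inequality $|1+w|\le\exp(\Re w+|w|^2/2)$ yields
\[
\log\Big|\frac{f(t+\zeta)}{f(t)}\Big|\le2C_1n|\zeta|+|\zeta|\Big|\frac{f'(t)}{f(t)}\Big|+\frac{|\zeta|^2}2\sum_j|t-a_j|^{-2}.
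\]
On the real axis, $f'/f=\Re\phi'+\sum_j\Re(t-a_j)^{-1}$. Up to a constant factor, this sum is the Hilbert transform of a positive measure of mass $m$. By the weak type $(1,1)$ inequality, it is $O(n/\eps)$ outside a set of measure $\eps/2$. By the Hardy--Littlewood inequality for $\sum_j\delta_{\Re a_j}$, outside another set of measure $\eps/2$ the $k$-th nearest zero to $t$ is at distance at least $c\eps k/n$, for every $k$. There $\sum_j|t-a_j|^{-2}\le Cn^2/\eps^2$. This proves (ii.).

For (iii.), let $\tilde f$ be obtained by replacing each $a_j$ by $\tilde a_j=\Re a_j-i|\Im a_j|$, so that $|\tilde f|=|f|$ on the real axis. On the upper half of the disc $|\zeta|<2$ put
\[
v=\frac1n\log|\tilde f|,\qquad G=1+C_1+\frac{i\tilde f'}{n\tilde f}.
\]
Then $\Re G\ge1$, and $\Im G$ is the horizontal derivative of $v$. Let $0<\eta<1/2$. The function $\log|t+i\eta-\tilde a_j|-\log|t-\tilde a_j|$ is non-negative and has integral $\pi\eta$ over $\R$. Hence $v(i\eta)\ge-C\eta$, while $v(t+i\eta)\le-1+C\eta$ for some $t\in J$. For all small $\eta$ we obtain
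\[
\int_0^1|\Im G(t+i\eta)|\,dt\ge\frac12,\qquad\int_0^1\Re G(t+i\eta)\,dt\le1+2C_1+\frac{\pi m}n\le C .
\]
So $|\arg G(t_0+i\eta)|\ge c_1$ for some $t_0\in[0,1]$, with $c_1$ independent of $\eta$.

The function $\arg G$ is harmonic and bounded by $\pi/2$. Seen from $t_0+i\eta$, the semicircle has harmonic measure at most $C\eta$, and the harmonic measure on the diameter has density at most $1/(\pi\eta)$. Therefore
\[
c_1\le C\eta+\frac1{\pi\eta}\int_{-2}^2\min\Big\{\frac\pi2,\Big|\frac{f'(t)}{nf(t)}\Big|\Big\}\,dt .
\]
Fixing a sufficiently small $\eta$ proves (iii.).
\end{proof}

\subsection{Proof of Proposition \ref{p:stable}}
Rescale the metric so that $h=1$. The frequency becomes $\Lambda=\lambda h\le An$. Normalise $u$ so that $S(y,1)=|u(p)|=1$, where $d(p,y)\le1$. Call a point $x$ \emph{regular} if \eqref{eq:regular} holds, in the rescaled metric, for some $s\le1$ and a constant $K$ depending only on $A$ and $d$. By Lemma \ref{l:bounded} and Vitali's covering lemma, it suffices to show that the regular points of $B_{21}(y)$ have volume at least $c$.

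\subsubsection{Analytic metrics}
We use normal coordinates at $y$. By (F3), $|u|\le e^{Cn}$ on the complex ball of radius $100$.

We first claim that $\Lambda+|\nabla u|/|u|\ge cn$ on a set $E\subseteq B_{21}$ of volume at least $c$. In case (a) this is trivial. In case (b), consider the unit vectors $\omega$ pointing from $p$ into the Euclidean ball of radius $1/4$ about $y'$. They form a set of measure at least $c$. For each of them, Lemma \ref{l:line}(iii.) applies to $f(\zeta)=u(p+10\zeta\omega)$. Integration in polar coordinates about $p$ proves the claim. By (F2), for every $x\in E$ there is a zero of $u$ in $B_s(x)$, where $s=C_2/n$.

Next let $\eps>0$. Lemma \ref{l:line}(i.), applied to $u(p+22\zeta\omega)$, gives $\int_{B_{21}}|\log|u||\le Cn$. Hence $|u|\ge e^{-Cn/\eps}$ on $B_{21}$ outside a set of volume $\eps$. For a given $\omega$, consider the lines parallel to $\omega$ that contain a point of $B_{21}$ where this bound holds. Parametrise them as $x_\perp+21\zeta\omega$ with $x_\perp\perp\omega$, and apply Lemma \ref{l:line}(ii.) to each. By Fubini's theorem, for all $x\in B_{21}$ outside a set of volume $C\eps$, the inequality
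\begin{equation}\label{eq:lines}
|u(x+\zeta\omega)|\le|u(x)|\exp\big(K_\eps n|\zeta|+K_\eps n^2|\zeta|^2\big),\qquad\zeta\in\C,\ |\zeta|\le1,
\end{equation}
holds for at least half of the directions $\omega$. Fix $\eps$ so that the exceptional set has volume at most $|E|/2$, and let $x\in E$ lie outside it.

Write $u(x+w)=\sum_kP_k(w)$, with $P_k$ homogeneous of degree $k$. Let $T\le n_0$ be a constant. Cauchy's estimate on $|\zeta|=T/n$ and \eqref{eq:lines} give $|P_k|\le C_T|u(x)|(n/T)^k$ on half of the unit sphere, and hence on half of the unit ball. By the Remez inequality \cite{BG}, the same bound multiplied by $C_3^k$ holds on the whole unit ball, where $C_3=C_3(d)$. Summing over $k$,
\[
|u(x+w)|\le2C_T|u(x)|\qquad\text{for }|w|\le T/(2C_3n).
\]
With $T=8C_2C_3$ and $n_0$ large, this shows that $x$ is regular. \qed

\subsubsection{Smooth surfaces}
We use an isothermal coordinate $z$ centred at $y$. On $B_b(y)$ the conformal factor is within $1\%$ of $1$, and the curvature is at most $1$ in modulus. Put
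\[
m=n+\Lambda^2,\qquad q=|\nabla u|^2+mu^2,\qquad\psi=\tfrac12\log q .
\]

\emph{Step 1: subharmonicity} (cf.\ \cite{Dong}). Let $\mathsf T$ be the trace-free part of the Hessian of $u$. In dimension two, $|\mathsf T\nabla u|^2=\frac12|\mathsf T|^2|\nabla u|^2$. Bochner's formula gives $\Delta q\ge2|\mathsf T|^2-2mq$. Also $\nabla q=2\mathsf T\nabla u+(2m-\Lambda^2)u\nabla u$, so by Cauchy--Schwarz
\[
|\nabla q|^2\le\big(\sqrt2|\mathsf T|\,|\nabla u|+2m|u|\,|\nabla u|\big)^2\le(2|\mathsf T|^2+4mq)\,q .
\]
Hence $\Delta\log(q+\eta)\ge-6m$ for every $\eta>0$. It follows that $\Psi=\psi+m|z|^2$ is subharmonic.

\emph{Step 2: a Taylor bound.} We have $\Psi(p)\ge0$, and $\Psi\le Cm$ on $|z|\le45$ by (F1). So the Riesz measure $\nu$ of $\Psi$ in $|z|<40$ has mass at most $Cm$. The difference between $\Psi$ and the logarithmic potential of $\nu$ is harmonic, with first and second derivatives $O(m)$ on $|z|\le30$. In particular, on $D=\{|z|<20\}$,
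\begin{equation}\label{eq:L32}
\|\nabla\psi\|_{L^{3/2}(D)}\le Cm .
\end{equation}
Here and below $\nabla\psi$ is the Euclidean gradient. We claim that for every $\eps>0$ there is $K$ such that, for all $x\in D$ outside a set of area $\eps$, we have $q(x)>0$, $|\nabla\psi(x)|\le Km$, and
\begin{equation}\label{eq:taylor}
\psi(x+w)\le\psi(x)+\nabla\psi(x)\cdot w+Km|w|^2,\qquad|w|\le1 .
\end{equation}
Put $\xi=w/(x-a)$. The remainder $\log|1+\xi|-\Re\xi$ is always at most $2|\xi|$, and it equals $-\frac12\Re\xi^2+O(|\xi|^3)$ when $|x-a|>2|w|$. Integrating over dyadic annuli about $x$, we see that its integral against $d\nu(a)$ is at most
\[
C|w|^2\Big(\sup_{\rho>0}\frac{\nu(\{|a-x|\le\rho\})}{\rho^2}+\sup_{\rho>0}\Big|\int_{|a-x|>\rho}\frac{d\nu(a)}{(x-a)^2}\Big|\Big).
\]
These are the Hardy--Littlewood maximal function and the maximal Beurling transform of $\nu$. Both are of weak type $(1,1)$ on finite measures \cite[Chapters 2 and 20]{Mat}. Together with \eqref{eq:L32}, this proves the claim.

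\emph{Step 3: steep points are regular.} Let $x$ be non-exceptional and put $v=|\nabla\psi(x)|$. Call $x$ \emph{steep} if $v\ge T\sqrt m$, where $T$ is large in terms of $K$. For steep $x$, move from $x$ in the direction $-\nabla\psi(x)$ for a distance $t_0=v/(2Km)\le\frac12$. By \eqref{eq:taylor}, at distance $t\le t_0$ we have $\sqrt q\le\sqrt{q(x)}\,e^{-tv/2}$. Bounding $u$ at the endpoint and $\nabla u$ along the segment gives
\[
|u(x)|\le\sqrt{q(x)}\Big(\frac{e^{-v^2/(4Km)}}{\sqrt m}+\frac{2.1}v\Big)\le\frac{3\sqrt{q(x)}}v .
\]
Hence $|\nabla u(x)|\ge\frac12\sqrt{q(x)}\ge\frac v6|u(x)|$. By (F2), $u$ has a zero in $B_s(x)$ with $s=C/v$, and $\Lambda s\le C$. By \eqref{eq:taylor}, $q\le Cq(x)$ on $B_{2s}(x)$, so $S(x,2s)\le Cs\sqrt{q(x)}$. By (F1), $S(x,s)\ge cs|\nabla u(x)|$. Thus $x$ is regular.

\emph{Step 4: conclusion.} Suppose that $\Lambda^2\ge n$, so that $m\le2\Lambda^2$, and take $\eps=1$. Let $x$ be non-exceptional and not steep. By (F2), $u$ has a zero in $B_s(x)$ with $s=C/\Lambda$. By \eqref{eq:taylor} and (F1),
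\[
S(x,2s)\le C\sqrt{q(x)/m}\le C\,S(x,s).
\]
So in this case all non-exceptional points are regular.

Suppose instead that $\Lambda^2<n$. Then $m\le2n$ and (b) holds. Since $\psi+m|z-p|^2$ is subharmonic, the mean of $\psi$ over the disc of radius $1/10$ about $p$ is at least $-n/50$. On $B_{1/2}(y')$, (F1) gives $\psi\le-n+C\sqrt n\le-n/2$. Poincar\'e's inequality now yields $\|\nabla\psi\|_{L^1(D)}\ge cn$. By \eqref{eq:L32} and H\"older's inequality, $|\nabla\psi|\ge c_1n$ on a set of area at least $c_1$. Take $\eps=c_1/2$, which fixes $K$ and $T$, and then take $n_0$ large. The non-exceptional points of this set are steep, and hence regular. \qed

\section{Good balls on concentric spheres}\label{s:spheres}

We shall apply Proposition \ref{p:stable} with a sufficiently large $A$ depending only on $d$. With the corresponding $c_0$, we call an open ball $B_\rho(y)$ \emph{good} if $\Q_u(y;\rho)\ge c_0$.

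\subsection{Monotonicity above the Planck scale}
Fix $z\in\M$, and for small $B_\rho=B_\rho(z)$ put
\[
\sH(\rho)=\int_{\partial B_\rho}u^2,\qquad\sI(\rho)=\int_{B_\rho}u^2,\qquad\sD(\rho)=\int_{\partial B_\rho}u\,\partial_\rho u=\int_{B_\rho}(|\nabla u|^2-\lambda^2u^2).
\]
Where $\sH>0$, define the growth rate $k=\sD/\sH$. Since $0\le\Delta\rho\le d/\rho$,
\begin{equation}\label{eq:H}
2k\le\sH'/\sH\le2k+d/\rho .
\end{equation}

\begin{lemma}\label{l:mono}
Let $\gamma=d+4$, let $\mu\ge\lambda$ and $L\ge bd/\mu$, and let $B_{2L}(z)$ be small. Then either
\begin{equation}\label{eq:slow}
S(z,L/2)\le e^{C\mu L}S(z,L/(2b)),
\end{equation}
or on $[L,2L]$ we have $\sH\ge\mu\sI$ and $k\ge\mu$, and $\rho^\gamma k(\rho)$ is non-decreasing.
\end{lemma}

\begin{proof}
Rellich's identity for the vector field $\rho\nabla\rho$ reads
\[
\rho\sD'=2\rho\int_{\partial B_\rho}(\partial_\rho u)^2+(d-2)\sD-2\lambda^2\sI+O_\M(\rho^2)(\sD+2\lambda^2\sI).
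\]
When $k\ge0$, Cauchy--Schwarz therefore gives $\sD'\ge2k^2\sH-(\sD+3\lambda^2\sI)/\rho$. Put $\kappa=\sH/\sI$. Using \eqref{eq:H}, we find that wherever $k,\kappa\ge\mu$,
\begin{equation}\label{eq:ode}
k'\ge-\gamma k/\rho,\qquad\kappa'\ge\kappa(2k-\kappa).
\end{equation}

Let $a=2(4b)^\gamma+1$, and let $\rho_0$ maximise $\sH(\rho)e^{-2a\mu\rho}$ on $[0,L]$. If $\rho_0\le L/(2b)$, then
\[
\sI(L)\le Le^{2a\mu L}\sH(\rho_0)\le CL^de^{2a\mu L}S(z,L/(2b))^2,
\]
and (F1) gives \eqref{eq:slow}.

Otherwise, maximality gives $\sH'/\sH\ge2a\mu$ and $\kappa\ge2a\mu$ at $\rho_0$. By \eqref{eq:H}, $k(\rho_0)\ge2(4b)^\gamma\mu$. Let $\rho$ increase from $\rho_0$ to $4b\rho_0$. As long as $k,\kappa>\mu$, the function $\sH$ increases, and \eqref{eq:ode} shows that $k\ge2\mu$ and that $\kappa$ increases whenever $\kappa<4\mu$. So neither $k$ nor $\kappa$ can reach $\mu$. Hence \eqref{eq:ode} holds on all of $[\rho_0,4b\rho_0]$, which contains $[L,2L]$.
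\end{proof}

\subsection{Stable shells}

\begin{lemma}\label{l:shell}
There is $n_1=n_1(d)$ with the following property. Let $B_{2\rho}(z)$ be small and $h\le\rho/(10b)$. Suppose that $k_0\le k\le e^3k_0$ on $[\rho-2bh,\rho+2bh]$, where $k_0\ge\lambda$ and $k_0h\ge n_1$. Then $B_{bh}(y)$ is good for some $y\in\partial B_\rho(z)$.
\end{lemma}

\begin{proof}
Put $n=k_0h\ge\lambda h$. For $y\in\partial B_\rho(z)$, let $y'$ be the point at distance $8h$ from $y$ on the geodesic to $z$. By (F1), Fubini's theorem and \eqref{eq:H},
\begin{align*}
\int_{\partial B_\rho}S(y,bh)^2\,dy&\le\frac{Ce^{2bn}}h\int_{\rho-2bh}^{\rho+2bh}\sH\le Ce^{Cn}\,\sH(\rho),\\
\int_{\partial B_\rho}S(y',h)^2\,dy&\le\frac{Ce^{2n}}h\int_{\rho-10h}^{\rho-6h}\sH\le Ce^{-10n}\,\sH(\rho).
\end{align*}
If $A$ and $n_1$ are large, the integral of $e^{-2An}S(y,bh)^2+e^{2n}S(y',h)^2$ is thus smaller than that of $u(y)^2$. So some $y$ satisfies both $S(y,bh)\le e^{An}|u(y)|$ and $S(y',h)\le e^{-n}|u(y)|$. Case (b) of Proposition \ref{p:stable} applies to it.
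\end{proof}

Now consider a small ball $B_r(x)$ and numbers $\mu\ge\lambda$ and $N$ such that
\begin{equation}\label{eq:hyp}
N\ge R:=\mu r\ge C_0,\qquad S(x,r)\le e^NS(x,r/100).
\end{equation}
Here $C_0$ is a large dimensional constant. For a small dimensional constant $c_1$, put
\[
\delta=c_1\frac{\log R}{\log N},\qquad t_-=\log\frac r{\sqrt R},\qquad t_+=\log\frac r{10},\qquad\Tc=[t_-+1,\ t_+-1].
\]
Note that $|\Tc|\ge\frac13\log R$.

\begin{proposition}\label{p:spheres}
Assume \eqref{eq:hyp}. Let $z\in B_{r/100}(x)$, and suppose that \eqref{eq:slow} fails for every $L\in[r/\sqrt R,r/4]$. Then for all $t\in\Tc$ outside a set of measure $|\Tc|/10$, the sphere $\partial B_{e^t}(z)$ contains the centre of a good ball that has radius at least $\delta e^t$ and lies in $B_r(x)$.
\end{proposition}

\begin{proof}
The second alternative of Lemma \ref{l:mono} holds throughout $[r/\sqrt R,r/2]$. So $\Theta(t):=\log(e^{\gamma t}k(e^t))$ is continuous and non-decreasing. We first bound its total increase. By monotonicity and \eqref{eq:H},
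\[
c\,r\,k(r/10)\le\log\frac{\sH(r/2)}{\sH(r/10)} .
\]
Here $\sH(r/2)\le Cr^{d-1}S(x,r)^2$, while (F1) gives
\[
\sH(r/10)\ge\mu\,\sI(r/10)\ge ce^{-R}r^{d-1}S(x,r/100)^2 .
\]
Thus $rk(r/10)\le CN$. Since $k\ge\mu$ and $R\le N$, we obtain $\Theta(t_+)-\Theta(t_-)\le C\log N$.

Put
\[
\beta(t)=e^tk(e^t)=e^{\Theta(t)-(\gamma-1)t},\qquad\sigma(t)=\max\{\delta,\ e^3n_1/\beta(t)\}.
\]
As $\beta(t)\ge\mu e^t\ge\sqrt R$, the function $\sigma$ is as small as we wish. Call $t\in\Tc$ \emph{stable} if
\[
\Theta(t+3b\sigma(t))-\Theta(t-3b\sigma(t))\le2 .
\]
For stable $t$, put $\rho=e^t$ and $h=\sigma(t)\rho$. Then $\log k$ oscillates by at most $3$ on $[\rho-2bh,\rho+2bh]$. The minimum $k_0$ of $k$ on this interval satisfies $k_0h\ge e^{-3}\beta(t)\sigma(t)\ge n_1$. So Lemma \ref{l:shell} provides the required ball.

It remains to bound the measure of the unstable $t$. For each integer $j\in[\Theta(t_-),\Theta(t_+)]$ choose $t_j$ with $\Theta(t_j)=j$. If $t$ is unstable, there is $j$ with $|j-\Theta(t)|\le1$ and $|t-t_j|\le3b\sigma(t)$. Then $\sigma(t)\asymp\sigma(t_j)$. So the unstable set has measure at most
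\[
C\sum_j\sigma(t_j)\le C\delta\log N+C\sum_j\frac1{\beta(t_j)} .
\]
For the $t_j$ in an interval $[\tau,\tau+1]$ we have $\beta(t_j)\asymp e^{j-(\gamma-1)\tau}$ and $\beta(t_j)\ge\mu e^\tau$. They contribute at most $C/(\mu e^\tau)$ to the last sum, which is therefore at most $C/\sqrt R$. The total is at most $Cc_1\log R+C/\sqrt R$. This is at most $|\Tc|/10$ if $c_1$ is small and $C_0$ is large.
\end{proof}

\section{Lower bound for the minority sign: Proof of Theorem \ref{t:main}}\label{s:lower}

We first prove a local form of the theorem, which we will also apply to random harmonics.

\begin{theorem}\label{t:local}
Let $\M$ be admissible and $B_r(x)$ small. Suppose that $N\ge r\lambda\ge C_0$ and $S(x,r)\le e^NS(x,r/100)$. Then
\[
\Q_u(x;r)\ge c\,\min\Big\{1,\frac{(\log r\lambda)^d}{(\log N)^{d-1}}\Big\}.
\]
\end{theorem}

\begin{proof}
We use the notation of Proposition \ref{p:spheres} with $\mu=\lambda$. Let $U$ be the union of the good balls contained in $B_r(x)$, and let $Z=B_{r/100}(x)$. By Vitali's lemma, $\Q_u(x;r)\ge c|U|/|Z|$. We may assume that $|U|\le|Z|/10$, and we need to show that
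\begin{equation}\label{eq:goal}
|U|\ge c\,\delta^{d-1}|\Tc|\,|Z| .
\end{equation}

Suppose that \eqref{eq:slow} holds at $z\in Z$ for some $L\in[r/\sqrt R,r/4]$. Then case (a) of Proposition \ref{p:stable}, with $h=L/(2b)$ and $n=\lambda h\ge\sqrt R/(2b)$, shows that $B_{L/2}(z)$ is good. Hence Proposition \ref{p:spheres} applies to every $z\in Z\setminus U$.

Choose $z\in Z$ and $t\in\Tc$ independently and uniformly. Then choose a uniform unit vector $\omega$ at $z$, and put $y=\exp_z(e^t\omega)$. The geodesic flow preserves Liouville measure, so for every measurable $E\subseteq\M$,
\begin{equation}\label{eq:liouville}
\Pb(y\in E\mid t)\le|E|/|Z| .
\end{equation}
In particular, the events $\{z\in U\}$ and $\{\partial B_{e^t}(z)\subseteq U\}$ each have probability at most $1/10$.

Let $\mathsf d$ denote the distance to $\M\setminus U$. With probability at least $7/10$, the sphere $\partial B_{e^t}(z)$ contains a point where $\mathsf d=0$ and a point where $\mathsf d\ge\delta e^t$. The sphere is connected, so it then contains a point where $\mathsf d=\delta e^t$. Since $\mathsf d$ is $1$-Lipschitz, the cap of radius $\delta e^t/2$ about that point lies in the layer
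\[
E_t:=\{\tfrac12\delta e^t\le\mathsf d\le2\delta e^t\}\subseteq U .
\]
Hence $\Pb(y\in E_t)\ge c\delta^{d-1}$. On the other hand, each point of $U$ belongs to $E_t$ only for $t$ in an interval of length $\log4$. By \eqref{eq:liouville},
\[
\Pb(y\in E_t)\le\frac1{|\Tc|\,|Z|}\int_\Tc|E_t|\,dt\le\frac{|U|\log4}{|\Tc|\,|Z|} .
\]
This proves \eqref{eq:goal}.
\end{proof}

To pass to larger balls we use the following observation. If $B_{3\rho}$ is small and $r\ge\rho$, then
\begin{equation}\label{eq:pack}
\Q_u(x;r)\ge c\inf_{y\in\M}\Q_u(y;\rho).
\end{equation}
Indeed, take a maximal disjoint family of balls of radius $\rho$ with centres within distance $r-\rho$ of $x$. These balls lie in $B_r(x)$, and their triples cover it.

\begin{proof}[Proof of Theorem \ref{t:main}]
The doubling estimate of \cite{DF}, valid for all smooth metrics, states that $S(y,2\rho)\le e^{C(\M)\lambda}S(y,\rho)$ for all balls. So for $\lambda\ge\lambda_0$, the growth condition in \eqref{eq:hyp} holds on every small ball with $N=\lambda^2$. Theorem \ref{t:local} now gives \eqref{eq:main} for $C_0/\lambda\le r\le r_0$. For $r>r_0$, use \eqref{eq:pack} with $\rho=r_0/3$.

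Finally let $r<C_0/\lambda$, and let $z\in B_{r/2}(x)$ be a zero of $u$. The ball $B_{r/2}(z)$ satisfies \eqref{eq:hyp} with $\mu=2C_0/r$, $R=C_0$ and $N=\lambda^2$. All the radii in Proposition \ref{p:spheres} are now comparable to $r$. If \eqref{eq:slow} holds for one of them, Lemma \ref{l:bounded} gives $\Q_u(x;r)\ge c$. Otherwise, good balls cover a proportion at least $c\delta^{d-1}$ of $\partial B_{e^t}(z)$ for most $t\in\Tc$. Integration in $t$ and Vitali's lemma give $\Q_u(x;r)\ge c\delta^{d-1}\ge c(\log\lambda)^{1-d}$.
\end{proof}

\section{Asymmetric spherical harmonics: Proof of Theorem \ref{t:sharp}}\label{s:sharp}

\subsection{Expansion about a point}
Let $(\theta,\omega)$ be polar coordinates about $x\in\Sc^d$. For each $m\ge0$, let $\{Y_{mj}\}_j$ be a basis of the spherical harmonics of degree $m$ on $\Sc^{d-1}$, orthonormal for the uniform probability measure. We call $m$ the \emph{angular degree}. The space $\Ec_\ell$ of spherical harmonics of degree $\ell$ on $\Sc^d$ consists of the functions
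\begin{equation}\label{eq:exp}
\sum_{m\le\ell}\sum_ja_{mj}\,p_m(\theta)Y_{mj}(\omega),
\end{equation}
where
\[
p_m(\theta)=(\sin\theta)^m\,G_m(\cos\theta)\prod_{i=0}^{m-1}\frac{\sqrt{(\ell-i)(\ell+i+d-1)}}{2i+d}.
\]
Here $G_m$ is the Gegenbauer polynomial of degree $\ell-m$ and index $m+\frac{d-1}2$, normalised by $G_m(1)=1$. By Gegenbauer's addition theorem, $H_\ell$ is given by \eqref{eq:exp} with i.i.d.\ standard Gaussian $a_{mj}$. We have $|G_m(\cos\theta)|\le1$, and so $G_m(\cos\theta)\ge1-\ell^2\theta^2/2$ by Bernstein's inequality. Therefore
\begin{equation}\label{eq:pm}
|p_m(\theta)|\le\frac{(\lambda\theta)^m}{m!},\qquad\text{and}\qquad p_m(\theta)\ge\frac12\Big(\frac{c\,\ell\theta}{m+1}\Big)^m\quad\text{if }m\le\frac\ell2,\ \theta\le\frac1\ell .
\end{equation}
Let $\Ec_{\ell,N}\subseteq\Ec_\ell$ be the subspace with angular degrees at most $N$.

\subsection{Existence of a barrier}

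\begin{proposition}\label{p:runge}
There is $C_*=C_*(d)$ with the following property. Let $R=r\ell\ge2$ and $0<\eps\le\frac12$, and let $N\le\ell/2$ be an integer with
\begin{equation}\label{eq:N}
\log N\ge C_*\big(\eps^{-1}(\log(R/\eps))^d\big)^{1/(d-1)} .
\end{equation}
Then there is $f\in\Ec_{\ell,N}$, with coefficient vector of norm at most $e^{N^2}$, such that
\[
|\{f<\tfrac12\}\cap B_r(x)|\le\eps|B_r(x)| .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:N}, $N$ exceeds any prescribed power of $R/\eps$ once $C_*$ is large. In particular, $r\le R/N$ is as small as we wish. Use normal coordinates at $x$, and rescale the metric so that $B_r(x)$ becomes $B_1$. Put $\Omega=B_{10d}$ and $\Lc=\Delta+\Lambda^2$, where $\Lambda=r\lambda\le2R$. Unlabelled norms are in $L^2(\Omega)$.

Subdivide the cube $Q_0=[-2,4]^d$ dyadically, so that the cubes of generation $j$ have side $s_j=6\cdot2^{-j}$. Put
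\[
n=\lceil C_1\log(R/\eps)\rceil,\qquad\delta=c_1(\eps/n)^{1/(d-1)} .
\]
We choose $c_1$ small, then $C_1$ large, and then $C_*$ large. Let $\Gamma$ be the union, over $0\le j\le n$, of the open $\delta s_j$-neighbourhoods of the one-dimensional edges of the cubes of generation $j$. Then
\[
|\Gamma|\le Cn\delta^{d-1}\le\tfrac12\eps|B_1| .
\]
Let $\Gc=B_1\setminus\Gamma$, and let $f$ be the orthogonal projection of $1$ onto $\Ec_{\ell,N}$ in $L^2(\Gc)$. Let $\phi$ be the function $(1-f)\mathbf 1_\Gc$, normalised in $L^2$. Then $\phi\perp\Ec_{\ell,N}$ and $\|1-f\|_{L^2(\Gc)}=\int\phi$. We show that this integral is small.

\emph{Step 1: there is $w\in H^1_0(\Omega)$ with}
\begin{equation}\label{eq:w}
\Lc w=\phi,\qquad\|w\|\le C,\qquad\|w\|_{L^2(\Omega\setminus B_2)}\le e^{-cN}.
\end{equation}
Split $\phi=\phi_1+\phi_2$ into the parts with angular degrees at most $N$ and greater than $N$. Both are supported in $\overline{B_1}$ and have norm at most $1$.

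The function $\phi_1$ is orthogonal to all of $\Ec_\ell$. So $\Lc w_1=\phi_1$ has a solution on the whole sphere, with angular degrees at most $N$. Outside $B_1$, each radial component of $w_1$ solves the homogeneous equation and is regular at the antipode of $x$. It is therefore a multiple of $p_m$. Subtracting an element of $\Ec_{\ell,N}$, we may assume that $w_1$ is supported in $\overline{B_1}$. The vector field $X=\sin\theta\,\partial_\theta$ satisfies $\nabla X=(\cos\theta)\,\mathrm{Id}$, and on $B_1$ we have $|X|\le1$ and $\Delta\operatorname{div}X\le0$. Integration by parts gives
\[
-\int\phi_1\,(2Xw_1+w_1\operatorname{div}X)=2\int\cos\theta\,|\nabla w_1|^2-\frac12\int w_1^2\,\Delta\operatorname{div}X\ge\|\nabla w_1\|^2 .
\]
With Poincar\'e's inequality this yields $\|w_1\|\le C$.

For $v\in H_0^1(\Omega)$ with angular degrees greater than $N$, the angular derivatives alone give
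\[
\|\nabla v\|^2-\Lambda^2\|v\|^2\ge4\tau^2\|v\|^2,\qquad\tau:=N/(40d).
\]
So $\Lc w_2=\phi_2$ has a solution in this class, with $\|w_2\|\le1$. The radial function $\chi(y)=(e^{\tau(|y|-1)}-1)_+$ vanishes on the support of $\phi_2$. Hence
\[
4\tau^2\|\chi w_2\|^2\le\|\nabla(\chi w_2)\|^2-\Lambda^2\|\chi w_2\|^2=\|w_2\nabla\chi\|^2\le\tau^2\|(\chi+1)w_2\|^2 .
\]
It follows that $\|\chi w_2\|\le1$, and $w=w_1+w_2$ satisfies \eqref{eq:w}.

\emph{Step 2: smallness propagates along $\Gamma$.} We have $\Lc w=0$ in $\Gamma$. Apply the three-ball inequality (see e.g.\ \cite{ARRV}) to the harmonic function $we^{\Lambda t}$. For Euclidean balls $B_{8\rho}(y)\subseteq\Gamma$ it gives
\[
\|w\|_{L^2(B_{2\rho}(y))}\le Ce^{CR}\,\|w\|_{L^2(B_\rho(y))}^\alpha\,\|w\|_{L^2(B_{8\rho}(y))}^{1-\alpha},\qquad\alpha=\alpha(d)\in(0,1).
\]
Let $y$ lie on an edge of a cube $Q$ of generation $n$. Every dyadic cube shares a vertex with its parent. So $y$ can be reached from a vertex of $Q_0$ by following at most $d+1$ edges of each ancestor of $Q$, and finally of $Q$ itself. Along the edges of generation $j$ we use balls of radius $\rho_j=\delta s_j/8$, with consecutive centres at most $\rho_j$ apart. This chain has $M\le Cn/\delta$ balls, and the first one lies outside $B_2$. By \eqref{eq:N}, $\alpha^M\ge N^{-1/4}$. Iterating the inequality and using \eqref{eq:w}, we get
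\begin{equation}\label{eq:tiny}
\|w\|_{L^2(B_{\rho_n}(y))}\le e^{CR}\exp(-cN\alpha^M)\le e^{-\sqrt N}.
\end{equation}

\emph{Step 3: the approximation.} For a cube $Q$ of generation $n$ with a vertex $y$, Poincar\'e's inequality gives
\[
\|w\|^2_{L^2(Q)}\le C\delta^{-d}\big(s_n^2\|\nabla w\|_{L^2(Q)}^2+\|w\|^2_{L^2(B_{\rho_n}(y))}\big).
\]
Also $\|\nabla w\|^2=\Lambda^2\|w\|^2-\int\phi w\le CR^2$. Sum over $Q$, using \eqref{eq:tiny}, and use \eqref{eq:w} outside $Q_0$. This gives $\|w\|^2\le C\delta^{-d}s_n^2R^2+e^{-\sqrt N}$. Let $\chi_0\in C_c^\infty(\Omega)$ be a fixed function equal to $1$ on $B_1$. Then $\int\phi=\int w\,\Lc\chi_0\le CR^2\|w\|$. For large $C_1$ and $C_*$ we conclude that
\[
\|1-f\|_{L^2(\Gc)}^2\le CR^6\delta^{-d}4^{-n}+CR^4e^{-\sqrt N}\le\tfrac18\eps|B_1| .
\]
By Chebyshev's inequality, $|\{f<\frac12\}\cap\Gc|\le\frac12\eps|B_1|$, as required.

\emph{Step 4: the coefficients.} The origin is at distance $s_j/3$ from the boundary of the cube of generation $j$ that contains it. So $\Gc\supseteq B_{s_n/6}$, and $\|f\|_{L^2(B_{s_n/6})}\le|\Gc|^{1/2}\le C$. On the annulus $s_n/12\le|y|\le s_n/6$ we have $1/N\le\ell\theta\le1$. There \eqref{eq:pm} gives $p_m\ge N^{-3N}$ for all $m\le N$. By the orthogonality of the $Y_{mj}$, the coefficient vector of $f$ has norm at most $N^{4N}\le e^{N^2}$.
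\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
Let $\eps$ be the asserted upper bound, with $C$ large. We may assume that $\eps\le\frac12$, which forces $\ell$ to be large. Since $1/\eps\le(\log\ell)^{d-1}$, we have $\log(R/\eps)\le d\log(R+\log\ell)$. So \eqref{eq:N} holds with $N=\lfloor\ell/2\rfloor$, and Proposition \ref{p:runge} proves the first assertion.

For $d=2$, let $\eps=C(\log R)^2/\log\ell\le\frac12$ and $N=\lfloor\ell/2\rfloor$. Repeat the construction with $n=\lceil C_1\log R\rceil$ and $\delta=c_1\eps/n$. Then $\log N$ still exceeds any prescribed multiple of $n/\delta$ and of $\log(R/\eps)$. Before rescaling, the squares $Q$ of generation $n$ have diameter at most $1/\ell$. So the zonal harmonic $Z_Q\in\Ec_\ell$ that equals $1$ at the centre of $Q$ is at least $\frac12$ on $Q$.

Replace the target function $1$ by $F=\sum_Q\chi_QZ_Q$, where $\chi_Q\in C_c^\infty(Q)$ equals $1$ at distance at least $\rho_n/2$ from $\partial Q$. Then $F\ge\frac12$ on $\Gc$. Steps 1 and 2 are unchanged. The function $\Lc F$ is bounded by $C\rho_n^{-2}$. Since $\partial Q$ consists of edges, its support is covered by $C4^n/\delta$ of the balls in \eqref{eq:tiny}. Therefore
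\[
\|F-f\|_{L^2(\Gc)}=\int\phi F=\int w\,\Lc F\le e^{-\sqrt N/2}.
\]
Hence $f>0$ outside a proportion $\eps$ of $B_r(x)$.
\end{proof}

\section{Random spherical harmonics: Proof of Theorems \ref{t:random} and \ref{t:ld}}\label{s:random}

\subsection{The barrier event}
Let $R,\eps,N$ be as in Proposition \ref{p:runge}, and assume that $N_1:=N^3\le\ell/2$. Let $a_{mj}$ be the coefficients of $H_\ell$ in \eqref{eq:exp}, and define
\[
\mathcal B:=\Big\{\sum_{m>N_1}\sum_je^{-4m}a_{mj}^2\le e^{-N_1}\Big\}.
\]
By Markov's inequality, $\Pb(\mathcal B)\ge\frac12$.

\begin{lemma}\label{l:event}
There is an event $\mathcal A$, determined by the $a_{mj}$ with $m\le N_1$, such that $\Pb(\mathcal A)\ge\exp(-CN_1^d)$, and such that $\Q_{H_\ell}(x;r)\le2\eps$ on $\mathcal A\cap\mathcal B$.
\end{lemma}

\begin{proof}
Let $f$ be given by Proposition \ref{p:runge}, and let $a^*_{mj}\in[-1,1]$ be the coefficients of $e^{-N^2}f$. Let $\mathcal A$ be the event that $|a_{mj}-a_{mj}^*|\le e^{-N_1}$ for all $m\le N_1$ and all $j$. These are at most $CN_1^{d-1}$ independent conditions, which gives the bound on $\Pb(\mathcal A)$.

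By \eqref{eq:pm}, on $B_r(x)$ we have $|p_m|\le e^{2R}$ for all $m$, and $|p_m|\le e^{-2m}$ for $m>N_1$. So on $\mathcal A\cap\mathcal B$ the mean square of $H_\ell-e^{-N^2}f$ over $B_r(x)$ is at most $2e^{-N_1}$. This difference is thus smaller than $\frac12e^{-N^2}$ in modulus, outside a proportion $8e^{2N^2-N^3}\le\eps$ of the ball. Hence $H_\ell>0$ outside a proportion $2\eps$.
\end{proof}

\subsection{Extreme deviations}

\begin{proof}[Proof of Theorem \ref{t:ld}]
The event in question is $\{\Q_{H_\ell}(x;r)\le\eps\}$. If $W\ge C\log\ell$, it is excluded by Theorem \ref{t:main}. Assume now that $W\le c\log\ell$. Then $B_r(x)$ is small.

For the lower bound, apply Lemma \ref{l:event} with $\eps/2$ in place of $\eps$. Since $R\ge1/\eps$, condition \eqref{eq:N} holds with $N=\lceil e^{CW}\rceil$, and $N^3\le\ell/2$ if $c$ is small. The events $\mathcal A$ and $\mathcal B$ are independent, and the bound follows.

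For the upper bound, put $N=e^{c'W}$ with $c'$ small. If $\eps_0$ is small, then $r\lambda\ge C_0$, $N\ge(r\lambda)^2$, and the lower bound in Theorem \ref{t:local} exceeds $\eps$. So the event forces $\sup_{B_r(x)}|H_\ell|>e^N|H_\ell(x)|$. By (F1) and Markov's inequality, its probability is at most
\[
\Pb\big(|H_\ell(x)|<e^{-N/2}\big)+\Pb\Big(\sup_{B_r(x)}|H_\ell|>e^{N/2}\Big)\le e^{-N/2}+Ce^{2r\lambda-N}\le e^{-\sqrt N}.\qedhere
\]
\end{proof}

\subsection{The scale of quasi-symmetry}

\begin{proof}[Proof of Theorem \ref{t:random}]
(i.) Fix a $1/\ell$-net of $\Sc^d$ with $O(\ell^d)$ points. With probability tending to $1$, we have $\sup|H_\ell|\le\ell^d$, and $|H_\ell|\ge\ell^{-d-1}$ at every point of the net. On this event, Theorem \ref{t:local} applies with $N=C\log\ell$ to all balls with $C/\ell\le r\le(\log\ell)/\ell$. Larger balls are covered by \eqref{eq:pack}.

(ii.) Fix $\eps\in(0,\frac12]$ and let $N=\lfloor(\log\ell)^{1/(6d)}\rfloor$. By the assumption on $r_\ell$, \eqref{eq:N} holds for large $\ell$. Take $I=\lfloor\ell^{1/10}\rfloor$ equally spaced points $x_i$ on a geodesic segment of length $1$. Let $a^{(i)}_{mj}$, $\mathcal A_i$ and $\mathcal B_i$ be the coefficients and events attached to $x_i$. Then $\Pb(\mathcal A_i)\ge\exp(-C\sqrt{\log\ell})$. With probability tending to $1$, all the $|a_{mj}^{(i)}|$ are at most $\log\ell$, and in that case all the $\mathcal B_i$ occur.

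For $m\le N_1$, the coefficient $a^{(i)}_{mj}$ is the mean of $H_\ell Y_{mj}$ over $\partial B_{1/\ell}(x_i)$, divided by $p_m(1/\ell)$. By \eqref{eq:pm}, $p_m(1/\ell)\ge\ell^{-o(1)}$. The covariance of $H_\ell$ at distance $\theta\le\pi/2$ is $O((\ell\theta)^{-1/2})$ \cite[Theorem 7.32.2]{Sz}. Hence two such coefficients attached to different points have covariance at most $\ell^{-9/20+o(1)}$ in modulus.

There are $\ell^{1/10+o(1)}$ of these coefficients in all. Their covariance matrix therefore differs from the identity by $o(1)$ in Hilbert--Schmidt norm. By Pinsker's inequality, their joint law is within $o(1)$ in total variation of that of independent standard Gaussians. The probability that no $\mathcal A_i$ occurs is thus at most
\[
\big(1-e^{-C\sqrt{\log\ell}}\big)^I+o(1)\longrightarrow0 .
\]
By Lemma \ref{l:event}, $\inf_x\Q_{H_\ell}(x;r_\ell)\le2\eps$ with probability tending to $1$.
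\end{proof}

\begin{thebibliography}{BGLS}

\bibitem[ARRV]{ARRV} G. Alessandrini, L. Rondi, E. Rosset and S. Vessella, \emph{The stability for the Cauchy problem for elliptic equations}, Inverse Problems 25 (2009), 123004.

\bibitem[BG]{BG} Yu. Brudnyi and M. Ganzburg, \emph{On an extremal problem for polynomials in $n$ variables}, Math. USSR Izv. 7 (1973), 345--356.

\bibitem[BGLS]{BGLS} L. Buhovsky, A. Gl\"ucksam, A. Logunov and M. Sodin, \emph{Translation-invariant probability measures on entire functions}, J. Anal. Math. 139 (2019); arXiv:1703.08101.

\bibitem[Do]{Dong} R.-T. Dong, \emph{Nodal sets of eigenfunctions on Riemann surfaces}, J. Differential Geom. 36 (1992), 493--506.

\bibitem[DF]{DF} H. Donnelly and C. Fefferman, \emph{Nodal sets of eigenfunctions on Riemannian manifolds}, Invent. Math. 93 (1988), 161--183.

\bibitem[GL]{GL} N. Garofalo and F.-H. Lin, \emph{Monotonicity properties of variational integrals, $A_p$ weights and unique continuation}, Indiana Univ. Math. J. 35 (1986), 245--268.

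\bibitem[Gl]{Gl} A. Gl\"ucksam, \emph{Bounds on the growth of subharmonic frequently oscillating functions}, arXiv:2004.06148.

\bibitem[Ha]{Han} X. Han, \emph{Distribution of the nodal sets of eigenfunctions on analytic manifolds}, arXiv:1611.09959.

\bibitem[KWY]{KWY} P. Kurlberg, I. Wigman and N. Yesha, \emph{The defect of toral Laplace eigenfunctions and arithmetic random waves}, Nonlinearity 34 (2021).

\bibitem[Lo]{Lo} A. Logunov, \emph{Nodal sets of Laplace eigenfunctions: proof of Nadirashvili's conjecture and of the lower bound in Yau's conjecture}, Ann. of Math. 187 (2018), 241--262.

\bibitem[LN]{LN} A. Logunov and F. Nazarov, forthcoming work, as reported in \cite[\S1.1]{MW}.

\bibitem[LPS]{LPS} A. Logunov, L. Priya and A. Sartori, \emph{Almost sharp lower bound for the nodal volume of harmonic functions}, Comm. Pure Appl. Math. 77 (2024).

\bibitem[Ma]{Mat} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

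\bibitem[MW]{MW} S. Muirhead and I. Wigman, \emph{Sign-balance of random Laplace eigenfunctions}, arXiv:2604.22567.

\bibitem[NPS]{NPS} F. Nazarov, L. Polterovich and M. Sodin, \emph{Sign and area in nodal geometry of Laplace eigenfunctions}, Amer. J. Math. 127 (2005), 879--910.

\bibitem[RS]{RS} A. R\"uland and M. Salo, \emph{Quantitative Runge approximation and inverse problems}, Int. Math. Res. Not. (2019), no.~20.

\bibitem[Sz]{Sz} G. Szeg\H{o}, \emph{Orthogonal polynomials}, 4th ed., American Mathematical Society, 1975.

\bibitem[Wa]{Wang} Z. Wang, \emph{Sharp lower bounds for the volumes of nodal and positivity sets of harmonic functions}, arXiv:2609.11444.

\end{thebibliography}

\end{document}
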